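\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\Box$\bigbreak}

\title{Colouring perfect graphs with bounded clique number in parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is {\em perfect} if in each of its induced subgraphs the chromatic number and the clique number agree. Such graphs can be coloured optimally in polynomial time, but the known algorithms are sequential, even for clique number three. We prove that for every fixed $k$, perfect graphs with clique number $k$ can be coloured optimally in NC, that is, deterministically in polylogarithmic time with polynomially many processors.

This follows from a theorem about integral polytopes in general. Given linear inequalities with small integer coefficients that define such a polytope, and one fractional solution, we find an integer solution in NC. No structure is assumed beyond integrality.
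\end{abstract}

\section{Introduction}

Graphs are finite and simple, and $\chi(G)$ and $\omega(G)$ are the chromatic number and clique number of $G$. A graph $G$ is {\em perfect} if $\chi(H)=\omega(H)$ for all its induced subgraphs $H$, and a colouring that uses $\omega(G)$ colours is {\em optimal}. All our algorithms are deterministic. ``Parallel time'' refers to a PRAM, with arithmetic charged by the bit, and NC is the class of problems that can be solved in polylogarithmic parallel time with polynomially many processors. We write $\log$ for the logarithm to base two.

Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS} used the ellipsoid method to colour perfect graphs optimally in polynomial time. Chudnovsky, Lagoutte, Seymour and Spirkl~\cite{CLSS} gave a combinatorial algorithm that takes time $O(n^{(k+1)^2})$ for $n$ vertices and clique number $k$; the case $k=3$ goes back to Tucker~\cite{Tucker}. Recently Ahmadi, Kothari and Tang~\cite{AKT} gave a polynomial-time algorithm for all perfect graphs, based on counting weighted walks.

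These algorithms assemble the colouring through long chains of dependent steps. Those of~\cite{AKT,GLS} search for a colour class by adding one maximum clique at a time to a list, which may take $n$ rounds. That of~\cite{CLSS} merges colourings along a decomposition tree whose depth is bounded only by a polynomial. NC algorithms are known for special classes, such as chordal graphs~\cite{NNS} and line graphs of bipartite graphs~\cite{LPV}, and for 4-colouring planar perfect graphs~\cite{He}. For general perfect graphs, Alizadeh~\cite{Alizadeh} finds a maximum clique in randomized parallel time about $\sqrt n$. As far as we know, no polylogarithmic-time algorithm with polynomially many processors was known, even with randomization, for 3-colouring the perfect graphs with clique number three. Our main result is:

\begin{thm}\label{main}
An algorithm whose input is a perfect graph $G$ with $n\ge 2$ vertices and clique number $k$; it finds an optimal colouring of $G$ in parallel time $(k\log n)^{O(1)}$, with $n^{O(k)}$ processors.
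\end{thm}

The implied constants are absolute. Thus the problem is in NC for each fixed $k$, and the time is still polylogarithmic when $k$ is polylogarithmic.

The proof uses perfection only through the integrality of a polytope, and gives a much more general theorem. For an integer $U\ge 1$, a {\em $U$-bounded system} is a list of inequalities
$$a_i\cdot x\le b_i\qquad (1\le i\le m)$$
in $x\in\mathbb{R}^n$, where $a_i\in \{-U,\ldots,U\}^n$ and $b_i\in\mathbb{Z}$, that includes $-x_j\le 0$ and $x_j\le U$ for $1\le j\le n$. Its solutions form a polytope $P$, which is {\em integral} if all its vertices are integer vectors. The {\em slack} of the $i$th inequality at $x$ is $s_i(x)=b_i-a_i\cdot x$, and the inequality is {\em tight} if its slack is zero. We use $N$ for the number of bits in the input.

\begin{thm}\label{round}
An algorithm whose input is a $U$-bounded system with integral polytope $P$, a rational point $x\in P$, and a vector $c\in\{-U,\ldots,U\}^n$. In parallel time $(\log (NU))^{O(1)}$, with $N^{O(1)}$ processors, it finds a vertex $z$ of $P$ such that $c\cdot z\ge \lfloor c\cdot x\rfloor$ and every inequality tight at $x$ is tight at $z$.
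\end{thm}

To colour $G$, we apply \ref{round} to the clique inequalities, starting from the vector with all entries $1/k$. This gives a stable set that meets every maximum clique, and we delete it and repeat. Sections 2--7 contain the proof of \ref{round}, and section 8 that of \ref{main}. In section 9 we obtain approximation schemes in NC for perfect graphs that have arbitrary clique number but polynomially many maximal cliques.

Our algorithm uses linear algebra, so it is not combinatorial in the sense of~\cite{CLSS}. Nor do we settle the parallel complexity of colouring all perfect graphs. That problem contains bipartite matching (colour the complement of a bipartite graph), which was placed in NC only this year~\cite{CGGRT}.

\section{Near-vertices}

Sequentially it is easy to get from a point of a polytope to a vertex: move within the current face until another inequality becomes tight, and repeat at most $n$ times. In parallel we must make many independent inequalities tight at once. Here is what was known.
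\begin{itemize}
\item Fractional bipartite matchings and flows can be rounded in NC~\cite{Cohen,GPST}, by changing many cycles simultaneously.
\item Mahajan and Varadarajan~\cite{MV} and Anari and Vazirani~\cite{AV} find perfect matchings in planar graphs (bipartite ones in~\cite{MV}) by moving from a point of the matching polytope to a vertex. They also depend on finding many disjoint cycles or closed walks.
\item The starting point in \ref{round} cannot be dispensed with unless $\mathrm{P}=\mathrm{NC}$. Given a circuit of NAND gates with fixed inputs, impose $z\ge 1-x$, $z\ge 1-y$, $z\le 2-x-y$ and $0\le z\le 1$ for each gate $z$ with inputs $x,y$. The polytope is a single integer point, and this point evaluates the circuit.
\end{itemize}

A general polytope has no cycles to work with. Instead we take steps that change many slacks by a noticeable factor, and stop changing a slack once it is very small. We will prove the following, in which $P$ need not be integral.

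\begin{thm}\label{near}
An algorithm whose input is a $U$-bounded system with polytope $P$, a rational point $x\in P$, a vector $c\in\{-U,\ldots,U\}^n$, and a number $\eta>0$ with $1/\eta$ an integer. In parallel time $(\log (NU/\eta))^{O(1)}$, with $N^{O(1)}$ processors, it finds $x'\in P$ such that
\begin{itemize}
\item $c\cdot x'\ge c\cdot x$, and every inequality tight at $x$ is tight at $x'$; and
\item there are $n$ indices $i$ with $s_i(x')\le \eta$ whose vectors $a_i$ are linearly independent.
\end{itemize}
\end{thm}

\noindent{\bf Proof of \ref{round}, assuming \ref{near}.}\ \ Apply \ref{near} with $\eta=1/(4n^2U^2)$, and consider an expression of $x'$ as a convex combination of vertices of $P$. (The algorithm does not need to find one.) Slacks at vertices are nonnegative integers. Hence, for each of the $n$ inequalities given by \ref{near}, the vertices at which it is not tight have total coefficient at most $\eta$. So the vertices at which all $n$ are tight have total coefficient at least $1-n\eta>0$. By linear independence there is only one such vertex, say $z$.

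Every coordinate of $x'-z$ therefore has absolute value at most $n\eta U=1/(4nU)$, and we obtain $z$ by rounding each coordinate of $x'$ to the nearest integer. The integer $c\cdot z$ is at least $c\cdot x'-1/4$, and so at least $\lfloor c\cdot x\rfloor$. Since $z$ has positive coefficient, every inequality tight at $x'$ is tight at $z$. This proves \ref{round}.\bbox

Several ingredients of the proof of \ref{near} are borrowed. Walking in a polytope while freezing the nearly tight inequalities is the method of Lovett and Meka~\cite{LM}. Scaling the step by the slacks is as in the Dikin walk~\cite{KN}. Weighting the inequalities to improve the inscribed ellipsoid is familiar from Lee and Sidford~\cite{LS}, and doubling the weights of offending inequalities from Clarkson~\cite{Clarkson}. Our potential function is a weighted form of Vaidya's volumetric barrier~\cite{Vaidya}. What we add is that, suitably combined, these halve the number of remaining degrees of freedom in polylogarithmically many steps.

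\section{Choosing signs}

The direction of each step will be a signed sum of basis vectors. Random signs would do, and the next result supplies them deterministically. It is known: the method is that of Karger and Koller~\cite{KK} and Mahajan, Ramos and Subrahmanyam~\cite{MRS}, and a sharper and far more efficient version is due to Ghaffari and Grunau~\cite{GG}. The weak form that we need has a short proof, so we give it. For $m\ge 2$ let $\lambda(m)=\lceil\log m\rceil+3$, and let $\|\cdot\|$ be the Euclidean norm.

\begin{thm}\label{signs}
An NC algorithm whose input is a list $u_1,\ldots,u_m\in\mathbb{Q}^d$ with $m\ge 2$; it finds $\sigma\in\{-1,1\}^d$ such that $|u_i\cdot\sigma|\le\lambda(m)\|u_i\|$ for all $i$.
\end{thm}
\Proof
Let $\lambda=\lambda(m)$. Zero vectors may be ignored. Scale each other $u_i$ so that the largest absolute value of an entry is $d$, and round its entries towards zero to obtain an integer vector $v_i$. Then $\|v_i\|\le\|u_i\|$, and $|(u_i-v_i)\cdot\sigma|\le d\le\|u_i\|$ for every $\sigma$. So it suffices to arrange that $|v_i\cdot\sigma|\le(\lambda-1)\|v_i\|$ for all $i$.

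Let $q=2d^2+1$ and $\delta=1/(8dm)$, and find a prime $p$ between $qm/\delta^2$ and $2qm/\delta^2$. For $J\subseteq\{1,\ldots,d\}$, the sum $\sum_{j\in J}v_{ij}\sigma_j$ takes at most $q$ values. A list of members of $\{-1,1\}^J$ has {\em error at most $e$} if, for each $i$, the distribution of this sum when $\sigma$ is a random term of the list is within total variation distance $e$ of its distribution when $\sigma$ is uniform in $\{-1,1\}^J$. If $|J|=1$, a list of length $p$ with $(p+1)/2$ positive terms has error at most $\delta$.

\medskip
\noindent(1) {\em Given lists of length $p$ for disjoint sets $J_1,J_2$, with errors at most $e_1,e_2$, we can find in NC a list of length $p$ for $J_1\cup J_2$ with error at most $e_1+e_2+\delta$.}

\medskip
The list of all $p^2$ concatenations has error at most $e_1+e_2$. Let $f_{ir}$ be the proportion of its terms for which the $i$th sum equals $r$. Index the two given lists by $\mathbb{Z}_p$. For $(\alpha,\beta,\alpha',\beta')\in\mathbb{Z}_p^4$, form the list whose $t$th term joins term $\alpha+\beta t$ of the first list to term $\alpha'+\beta' t$ of the second, and define $f'_{ir}$ for this list in the same way.

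If the quadruple is random, these $p$ pairs of indices are uniform and pairwise independent, so $f'_{ir}$ has mean $f_{ir}$ and variance at most $f_{ir}/p$. Hence some quadruple satisfies $\sum_{i,r}(f'_{ir}-f_{ir})^2\le m/p$, and we find one by trying them all. By the Cauchy--Schwarz inequality, $\sum_r|f'_{ir}-f_{ir}|\le\sqrt{qm/p}\le\delta$ for each $i$. This proves (1).

\medskip
Applying (1) along a balanced binary tree, we obtain a list for $\{1,\ldots,d\}$ with error at most $(2d-1)\delta<1/(4m)$. By Hoeffding's inequality, a uniform $\sigma$ has $|v_i\cdot\sigma|>(\lambda-1)\|v_i\|$ with probability at most $2e^{-(\lambda-1)^2/2}\le 1/(2m)$. So for each $i$ the proportion of terms of our list that fail is less than $1/m$, and some term works for every $i$. We test all the terms. This proves \ref{signs}.\bbox

\section{Two facts about determinants}

Let $V$ be a subspace of $\mathbb{R}^n$ of dimension $d$, and $H$ a positive definite quadratic form on $V$. We write $\det_V H$ for the determinant of the matrix of $H$ in an orthonormal basis of $V$ (it is $1$ if $d=0$). For a linear form $u$ on $V$, let
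$$|u|_H^2=\max\{u(y)^2: y\in V,\ H(y)\le 1\}.$$
In coordinates this is $u^{T}H^{-1}u$. If $e_1,\ldots,e_d$ is an $H$-orthogonal basis, it equals $\sum_j u(e_j)^2/H(e_j)$.

\begin{thm}\label{jensen}
Let $u_1,\ldots,u_m$ be linear forms on $V$ such that $H=\sum_i u_i^2$ is positive definite, and let $\theta_1,\ldots,\theta_m>0$. Then
$$\log{\det}_V\Big(\sum_i\theta_iu_i^2\Big)\ge\log{\det}_VH+\sum_i|u_i|_H^2\log\theta_i.$$
\end{thm}
\Proof
By the Cauchy--Binet formula there are numbers $p_B\ge 0$, indexed by the $d$-element subsets $B$ of $\{1,\ldots,m\}$ and not depending on $\theta$, such that
$$\frac{\det_V(\sum_i\theta_iu_i^2)}{\det_VH}=\sum_Bp_B\prod_{i\in B}\theta_i.$$
Setting $\theta=(1,\ldots,1)$ shows that $\sum_Bp_B=1$. Differentiating with respect to $\theta_i$ at that point shows that $\sum_{B\ni i}p_B=u_i^TH^{-1}u_i$. By the concavity of the logarithm, the logarithm of the right side is at least $\sum_Bp_B\sum_{i\in B}\log\theta_i=\sum_i|u_i|_H^2\log\theta_i$. This proves \ref{jensen}.\bbox

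\begin{thm}\label{restrict}
Let $H$ be positive definite on $V$, with $H(y)\le\|y\|^2$ for all $y\in V$, and let $V'$ be a subspace of $V$. Then $\det_VH\le\det_{V'}H\le 1$.
\end{thm}
\Proof
Extend an orthonormal basis of $V'$ to one of $V$. In a positive definite matrix, the ratio of a leading principal minor to the previous one is at most the new diagonal entry, and here every diagonal entry is at most one. This proves \ref{restrict}.\bbox

\section{Moving towards a vertex}

Now we describe the algorithm \ref{near}. Fix its input, and let
$$\lambda=\lambda(m),\qquad M=8mnU^2/\eta^2,\qquad D=16\lambda Mn^2(nU)^n.$$
The algorithm maintains a point $x\in P$, initially the given one. An index $i$ is {\em frozen} if $s_i(x)\le\eta$, and {\em active} otherwise. Let
$$V=\{y\in\mathbb{R}^n: c\cdot y=0,\mbox{ and }a_i\cdot y=0\mbox{ for all frozen }i\},$$
and $d=\dim V$. We only move in directions that belong to $V$. Thus $c\cdot x$ and the frozen slacks do not change, frozen indices stay frozen, and $V$ can only shrink.

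Each active index $i$ has a {\em weight} $w_i\ge 1/m$. For active $i$ and $y\in V$, let $r_i(y)=a_i\cdot y/s_i(x)$; this is the fraction of the $i$th slack used up by moving from $x$ to $x+y$. Define
$$H=\sum_iw_ir_i^2,\qquad \ell_i=|r_i|_H^2,$$
where, as in all sums over $i$ in this section and the next, $i$ ranges over the active indices. For each $j$, the inequality $-x_j\le 0$ is either frozen, in which case $y_j=0$ throughout $V$, or active with slack at most $U$. Consequently
\begin{equation}\label{lower}
H(y)\ge\frac{\|y\|^2}{mU^2}\quad\mbox{for all }y\in V,\tag{L}
\end{equation}
and in particular $H$ is positive definite. Also $w_i\ell_i\le 1$, because $w_ir_i^2\le H$.

The algorithm runs in {\em phases}, until $d=0$. At the start of a phase we set $d_0=d$ and give every active index weight $1/m$. Then, as long as $d>d_0/2$, we make a {\em move}, which consists of four steps.
\begin{enumerate}
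\item While there is an active $i$ with $\ell_i>1$, double $w_i$ for all such $i$ at once, and recompute $H$ and the numbers $\ell_i$. We call each repetition a {\em round}.
\item Find an $H$-orthogonal basis $e_1,\ldots,e_d$ of $V$ with $1/4\le H(e_j)\le 1$ for all $j$. Apply \ref{signs} to the vectors $(r_i(e_1),\ldots,r_i(e_d))$, taking the zero vector for frozen $i$, to obtain signs $\sigma_1,\ldots,\sigma_d$. Let $h=\frac1{4\lambda}\sum_j\sigma_je_j$.
\item Find $g\in V$, with all entries multiples of $1/D$, such that $\sqrt{H(g-h)}\le 1/(16\lambda)$. If $\sum_iw_i\ell_ir_i(g)<0$, negate both $g$ and $h$.
\item Replace $x$ by $x+g$, and update the frozen indices, $V$ and $d$. The indices that are still active keep their weights.
\end{enumerate}

When $d=0$, the vectors $a_i$ with $i$ frozen span a space of dimension $n$ or $n-1$. In the first case we output $x$. In the second, let $y\ne 0$ be orthogonal to all of them. Then $c\cdot y\ne 0$ since $d=0$, and we may assume that $c\cdot y>0$. We output $x+ty$, where $t$ is maximum with $x+ty\in P$. At this point some inequality with $a_i\cdot y>0$ is tight, and its vector $a_i$ is independent of the frozen ones. In either case the output is as required in \ref{near}, since the inequalities that are tight initially are frozen throughout.

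The purpose of step 3 is partly to keep the numbers short, and we show in section 7 that $g$ exists. First we check that the moves stay inside $P$.

\begin{thm}\label{weights}
Every weight is always less than two, and step 1 takes at most $\lambda$ rounds.
\end{thm}
\Proof
If $w_i$ is about to be doubled then $\ell_i>1$, so $w_i<1$ because $w_i\ell_i\le 1$. This gives the first assertion. During step 1 the form $H$ only increases, so each $\ell_i$ only decreases. Hence an index doubled in round $t$ was doubled in all the earlier rounds, and so $2^{t-1}/m<1$. This proves \ref{weights}.\bbox

\begin{thm}\label{direction}
After step 3, $|r_i(g)|\le\sqrt{\ell_i}/2\le 1/2$ for every active $i$, and $H(g)\ge d/(2^8\lambda^2)$.
\end{thm}
\Proof
Since $H(e_j)\le 1$ for each $j$, we have $\sum_jr_i(e_j)^2\le\ell_i$, and so $|r_i(h)|\le\sqrt{\ell_i}/4$ by \ref{signs}. From the definition of $\ell_i$,
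$$|r_i(g-h)|\le\sqrt{\ell_iH(g-h)}\le\sqrt{\ell_i}/16.$$
As $\ell_i\le 1$ after step 1, the first assertion follows. By orthogonality $H(h)\ge d/(64\lambda^2)$, whatever the signs are, and so
$$\sqrt{H(g)}\ge\frac{\sqrt d}{8\lambda}-\frac1{16\lambda}\ge\frac{\sqrt d}{16\lambda}.$$
This proves \ref{direction}.\bbox

Step 4 multiplies the slack of each active $i$ by $1-r_i(g)\ge 1/2$, so $x$ remains in $P$. It is convenient to split step 4 into two halves. In the first, $x$ changes, and with it $r_i$ and $H$, but $V$ and the set of active indices are kept as they were. In the second, the new indices are frozen. The terms of $H$ that are then dropped vanish on the new $V$, so the second half just restricts $H$ to a subspace.

At all times, including between the two halves, the slacks that occur in $H$ exceed $\eta/2$. Since $\|a_i\|^2\le nU^2$ and $w_i<2$, it follows that
\begin{equation}\label{upper}
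H(y)\le M\|y\|^2\quad\mbox{for all }y\in V.\tag{U}
\end{equation}

\section{Counting the moves}

Let $\Lambda=\lceil\log(mU^2M)\rceil$; thus $\Lambda=O(\log(mnU/\eta))$. The following is the heart of the proof.

\begin{thm}\label{count}
Every phase has at most $2^{18}\lambda^4\Lambda^2$ moves.
\end{thm}
\Proof
Fix a phase, and let $\Phi=\log\det_V(H/M)$ and $W=\sum_iw_i$. By \eqref{lower}, $\Phi\ge-d_0\Lambda$ at the start of the phase. By \eqref{upper} and \ref{restrict}, $\Phi\le 0$ at all times, and the second half of step 4 does not decrease $\Phi$. We examine the two other ways in which $\Phi$ changes. Both are applications of \ref{jensen} to the forms $u_i=\sqrt{w_i}\,r_i$, for which $|u_i|_H^2=w_i\ell_i$.

\medskip
\noindent(1) {\em Each round of step 1 increases $\Phi$ by at least as much as it increases $W$.}

\medskip
Let $I$ be the set of indices whose weights are doubled. By \ref{jensen}, with $\theta_i=2$ for $i\in I$ and $\theta_i=1$ otherwise, $\Phi$ increases by at least $\sum_{i\in I}w_i\ell_i\ge\sum_{i\in I}w_i$. This proves (1).

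\medskip
\noindent(2) {\em The first half of step 4 increases $\Phi$ by at least $d^2/(2^{15}\lambda^4W)$.}

\medskip
Let $\rho_i=r_i(g)$, where $r_i$ and $\ell_i$ have their values just before step 4. The $i$th term of $H$ is multiplied by $\theta_i=(1-\rho_i)^{-2}$. For $|\rho|\le 1/2$ we have $-\ln(1-\rho)\ge\rho+\rho^2/3$; this is because the difference of the two sides vanishes at zero, and its derivative $\rho\,(1/(1-\rho)-2/3)$ is nonpositive on $[-1/2,0]$ and nonnegative on $[0,1/2]$. So by \ref{jensen} and the choice of sign in step 3, $\Phi$ increases by at least
$$\frac{2}{\ln 2}\sum_iw_i\ell_i\Big(\rho_i+\frac{\rho_i^2}{3}\Big)\ge\frac12\sum_iw_i\ell_i\rho_i^2.$$
By \ref{direction}, $\ell_i\ge 4\rho_i^2$ and $\sum_iw_i\rho_i^2=H(g)\ge d/(2^8\lambda^2)$. Using the Cauchy--Schwarz inequality, we obtain
$$\frac12\sum_iw_i\ell_i\rho_i^2\ge 2\sum_iw_i\rho_i^4\ge\frac2W\Big(\sum_iw_i\rho_i^2\Big)^2\ge\frac{d^2}{2^{15}\lambda^4W}.$$
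This proves (2).

\medskip
Thus $\Phi$ never decreases during the phase, and its total increase is at most $d_0\Lambda$. Initially $W\le 1$, and $W$ grows only in step 1; so (1) implies that $W\le 1+d_0\Lambda\le 2d_0\Lambda$ throughout. Every move starts with $d>d_0/2$. By (2), it therefore increases $\Phi$ by at least
$$\frac{(d_0/2)^2}{2^{15}\lambda^4\cdot 2d_0\Lambda}=\frac{d_0}{2^{18}\lambda^4\Lambda}.$$
This proves \ref{count}.\bbox

Each phase at least halves $d$, so there are at most $1+\log n$ phases. By \ref{weights} and \ref{count}, the whole algorithm performs $O(\Lambda^8)$ rounds and steps.

\section{Keeping the numbers short}

We use the standard fact that products, determinants, inverses and ranks of rational matrices can be computed exactly in NC, as can comparisons and integer parts of rational numbers~\cite{BCP,BGH,Csanky}. Fractions need not be in lowest terms.

\begin{thm}\label{implement}
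Each round of step 1, each of steps 2, 3 and 4, and the computation of the output can be carried out in parallel time $(\log N)^{O(1)}$ with $N^{O(1)}$ processors.
\end{thm}
\Proof
Only $x$ and the weights are carried from one move to the next. The point $x$ lies in $[0,U]^n$ and differs from the input point by a vector of multiples of $1/D$. So it can be stored over one fixed denominator, in $N^{O(1)}$ bits. Each weight is less than two and is of the form $2^t/m$ with $t\ge 0$. Everything else will be computed afresh from these data by a bounded number of stages of matrix operations, and so also has $N^{O(1)}$ bits.

Let $E$ be the matrix whose rows are $c$ and the vectors $a_i$ with $i$ frozen. By computing in parallel the ranks of all initial segments of its rows, and then of the columns of the rows selected, we find a maximal nonsingular square submatrix. Cramer's rule gives a basis $y_1,\ldots,y_d$ of $V$ whose entries are zero or, up to sign, minors of $E$. (If $E=0$ take the standard basis.) These entries are integers of absolute value at most $(nU)^n$. We compute the matrix of $H$ in this basis, and its inverse gives all the numbers $\ell_i$.

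For step 2, subtract from each $y_j$ its $H$-orthogonal projection onto the span of $y_1,\ldots,y_{j-1}$. This requires one linear system for each $j$, and we solve them simultaneously. Multiplying each resulting vector by a suitable power of two gives $e_1,\ldots,e_d$, and then we apply \ref{signs}.

For step 3, write $h=\sum_j\alpha_jy_j$, and obtain $g$ by rounding each $\alpha_j$ to a multiple of $1/D$. Then $g\in V$, its entries are multiples of $1/D$, and $\|g-h\|\le n^2(nU)^n/D$. By \eqref{upper} and the choice of $D$,
$$\sqrt{H(g-h)}\le\sqrt M\,\|g-h\|\le\frac1{16\lambda}.$$
Step 4 is an addition and $m$ comparisons. The output needs one vector in a null space, found as above, and the minimum of at most $m$ ratios. This proves \ref{implement}.\bbox

Together with the bound at the end of section 6, this completes the proof of \ref{near}, and hence of \ref{round}.

\section{Finding the colour classes}

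For $x\in\mathbb{R}^{V(G)}$ and $K\subseteq V(G)$, let $x(K)=\sum_{v\in K}x_v$. We need the following theorem of Chv\'atal~\cite{Chvatal}, which rests on work of Lov\'asz and Fulkerson.

\begin{thm}\label{chvatal}
If $G$ is perfect, the vectors $x\ge 0$ with $x(K)\le 1$ for every clique $K$ form a polytope whose vertices are the incidence vectors of the stable sets of $G$.
\end{thm}

A {\em clique list} for $G$ is a list of cliques such that every clique of $G$ is a subset of one of them. By intersecting its members with $X\subseteq V(G)$ we obtain a clique list for the subgraph induced on $X$.

\begin{thm}\label{listalg}
An algorithm whose input is a perfect graph $G$ with $n\ge 2$ vertices and a clique list with $m$ members; it finds an optimal colouring of $G$ in parallel time $\omega(G)(\log(mn))^{O(1)}$, with $(mn)^{O(1)}$ processors.
\end{thm}
\Proof
The largest member of the list has size $k=\omega(G)$. Take the inequalities $0\le x_v\le 1$ for $v\in V(G)$, and $x(K)\le 1$ for each member $K$. This is a $1$-bounded system, and its polytope is integral by \ref{chvatal}. The vector with all entries $1/k$ is a solution. Every clique of size $k$ is a member of the list, and its inequality is tight at this vector.

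Apply \ref{round} with $c=0$. It returns a stable set $S$ that meets every clique of size $k$, and we make $S$ a colour class. The graph obtained by deleting $S$ is perfect and has clique number $k-1$. We delete $S$ from the members of the list and repeat, $k$ times in all. This proves \ref{listalg}.\bbox

\noindent{\bf Proof of \ref{main}.}\ \ For $j=1,2,\ldots$ in turn, test all $j$-element sets of vertices in parallel, and stop when none is a clique. This lists all the nonempty cliques within the claimed bounds, and there are at most $n^k$ of them. Now apply \ref{listalg}. This proves \ref{main}.\bbox

We remark that the input need not be known to be perfect. The algorithm \ref{near} works for every graph, and we can check whether rounding its output gives a stable set meeting every maximum clique. So, within the same bounds, we obtain either an optimal colouring or the correct conclusion that the graph is not perfect.

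\section{Large clique number}

Dahlhaus and Karpinski~\cite{DK} list the $m$ maximal cliques of an $n$-vertex graph in parallel time $(\log(mn))^{O(1)}$ with $(mn)^{O(1)}$ processors. So \ref{listalg} needs only polynomially many processors for every class of perfect graphs with polynomially many maximal cliques; the perfect graphs with no induced cycle of length four are an example~\cite{Farber}. If we allow a small loss, the factor $\omega(G)$ in the time can be removed as well.

\begin{thm}\label{approxcol}
An algorithm whose input is a perfect graph $G$ with $n\ge 2$ vertices, a clique list with $m\ge 2$ members, and $\varepsilon\in(0,1]$ with $1/\varepsilon$ an integer. It colours $G$ with at most $(1+\varepsilon)\omega(G)$ colours, in parallel time $(\varepsilon^{-1}\log(mn))^{O(1)}$ with $(mn)^{O(1)}$ processors.
\end{thm}
\Proof
Let $\lambda=\lambda(m)$. If an induced subgraph has clique number at most $k$, then \ref{signs}, applied to the incidence vectors of its clique list, partitions it into two induced subgraphs with clique number at most $(k+\lambda\sqrt k)/2$. Let $k_0=\omega(G)$ and $k_{j+1}=\lfloor(k_j+\lambda\sqrt{k_j})/2\rfloor$, and let $t$ be minimum with $k_t\le(8\lambda/\varepsilon)^2$. For $j<t$ we have $\lambda/\sqrt{k_j}<\varepsilon/8$, and so $k_{j+1}\le 9k_j/16$. Hence $t=O(\log n)$, and
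$$\sum_{j<t}\frac{\lambda}{\sqrt{k_j}}\le\frac{\varepsilon}{8}\sum_{i\ge 0}\Big(\frac34\Big)^i=\frac\varepsilon2.$$
Splitting all parts in parallel $t$ times gives $2^t$ induced subgraphs with clique number at most $k_t$. We colour them simultaneously by \ref{listalg}, with disjoint sets of colours. The number of colours is at most
$$2^tk_t\le k_0\prod_{j<t}\big(1+\lambda/\sqrt{k_j}\big)\le e^{\varepsilon/2}k_0\le(1+\varepsilon)\omega(G).$$
This proves \ref{approxcol}.\bbox

The vector $c$ in \ref{round} gives a similar result for stable sets. We use the algorithm of Luby and Nisan~\cite{LN}. Given nonnegative $A,b,c$, it finds $x\ge 0$ with $Ax\le b$ and $c\cdot x$ at least $1-\varepsilon$ times the maximum, in parallel time $(\varepsilon^{-1}\log N)^{O(1)}$ with polynomially many processors.

\begin{thm}\label{approxstable}
An algorithm whose input is as in \ref{approxcol}, together with positive integer weights on the vertices. It finds a stable set with at least $1-\varepsilon$ times the maximum weight, in parallel time $(\varepsilon^{-1}\log N)^{O(1)}$ with $(N/\varepsilon)^{O(1)}$ processors.
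\end{thm}
\Proof
Let $U=4n/\varepsilon$, and scale the weights so that the largest is $U$. Let $\alpha\ge U$ be the maximum scaled weight of a stable set, and let $c$ be the vector of scaled weights rounded down. The Luby--Nisan algorithm gives a point $x$ of the polytope in \ref{chvatal} with $c\cdot x\ge(1-\varepsilon/2)(\alpha-n)$. Then \ref{round} gives a stable set of scaled weight at least
$$c\cdot x-1\ge(1-\varepsilon/2)\alpha-2n\ge(1-\varepsilon)\alpha.$$
This proves \ref{approxstable}.\bbox

In particular, maximum weight stable set has an NC approximation scheme in perfect graphs with bounded clique number. We do not know whether the factor $\omega(G)$ can be removed from \ref{listalg} while keeping the colouring optimal, or whether the exponent of the number of processors in \ref{main} can be made independent of $k$.

\begin{thebibliography}{99}

\bibitem{AKT} A. A. Ahmadi, P. K. Kothari and Y. Tang, ``A polynomial-time algorithm for coloring perfect graphs based on walk counting'', arXiv:2607.09309 (2026).

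\bibitem{Alizadeh} F. Alizadeh, ``A sublinear-time randomized parallel algorithm for the maximum clique problem in perfect graphs'', {\em Proc. SODA} (1991).

\bibitem{AV} N. Anari and V. V. Vazirani, ``Planar graph perfect matching is in NC'', {\em J. ACM} 67 (2020); arXiv:1709.07822.

\bibitem{BCP} A. Borodin, S. Cook and N. Pippenger, ``Parallel computation for well-endowed rings and space-bounded probabilistic machines'', {\em Information and Control} 58 (1983), 113--136.

\bibitem{BGH} A. Borodin, J. von zur Gathen and J. Hopcroft, ``Fast parallel matrix and GCD computations'', {\em Information and Control} 52 (1982), 241--256.

\bibitem{CGGRT} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj and T. Thierauf, ``Bipartite matching is in NC'', preprint (2026). See also S. Kopparty and S. Saraf, ``On the CGGRT criterion for detecting bipartite perfect matchings in NC'', arXiv:2607.15554.

\bibitem{CLSS} M. Chudnovsky, A. Lagoutte, P. Seymour and S. Spirkl, ``Colouring perfect graphs with bounded clique number'', {\em J. Combin. Theory Ser. B} 122 (2017), 757--775; arXiv:1707.03747.

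\bibitem{Chvatal} V. Chv\'atal, ``On certain polytopes associated with graphs'', {\em J. Combin. Theory Ser. B} 18 (1975), 138--154.

\bibitem{Clarkson} K. L. Clarkson, ``Las Vegas algorithms for linear and integer programming when the dimension is small'', {\em J. ACM} 42 (1995), 488--499.

\bibitem{Cohen} E. Cohen, ``Approximate max-flow on small depth networks'', {\em SIAM J. Comput.} 24 (1995), 579--597.

\bibitem{Csanky} L. Csanky, ``Fast parallel matrix inversion algorithms'', {\em SIAM J. Comput.} 5 (1976), 618--623.

\bibitem{DK} E. Dahlhaus and M. Karpinski, ``A fast parallel algorithm for computing all maximal cliques in a graph and the related problems'', {\em Proc. SWAT} (1988).

\bibitem{Farber} M. Farber, ``On diameters and radii of bridged graphs'', {\em Discrete Math.} 73 (1989), 249--260.

\bibitem{GG} M. Ghaffari and C. Grunau, ``Work-efficient parallel derandomization II: optimal concentrations via bootstrapping'', {\em Proc. STOC} (2024); arXiv:2311.13771.

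\bibitem{GPST} A. V. Goldberg, S. A. Plotkin, D. B. Shmoys and \'E. Tardos, ``Using interior-point methods for fast parallel algorithms for bipartite matching and related problems'', {\em SIAM J. Comput.} 21 (1992), 140--150.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver, {\em Geometric Algorithms and Combinatorial Optimization}, Springer, 1988.

\bibitem{He} X. He, ``Efficient parallel and sequential algorithms for 4-coloring perfect planar graphs'', {\em Algorithmica} 5 (1990), 545--559.

\bibitem{KN} R. Kannan and H. Narayanan, ``Random walks on polytopes and an affine interior point method for linear programming'', {\em Math. Oper. Res.} 37 (2012), 1--20.

\bibitem{KK} D. R. Karger and D. Koller, ``(De)randomized construction of small sample spaces in NC'', {\em J. Comput. System Sci.} 55 (1997), 402--413.

\bibitem{LS} Y. T. Lee and A. Sidford, ``Path finding methods for linear programming'', {\em Proc. FOCS} (2014).

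\bibitem{LPV} G. Lev, N. Pippenger and L. G. Valiant, ``A fast parallel algorithm for routing in permutation networks'', {\em IEEE Trans. Comput.} 30 (1981), 93--100.

\bibitem{LM} S. Lovett and R. Meka, ``Constructive discrepancy minimization by walking on the edges'', {\em SIAM J. Comput.} 44 (2015), 1573--1582.

\bibitem{LN} M. Luby and N. Nisan, ``A parallel approximation algorithm for positive linear programming'', {\em Proc. STOC} (1993).

\bibitem{MV} M. Mahajan and K. R. Varadarajan, ``A new NC-algorithm for finding a perfect matching in bipartite planar and small genus graphs'', {\em Proc. STOC} (2000).

\bibitem{MRS} S. Mahajan, E. A. Ramos and K. V. Subrahmanyam, ``Solving some discrepancy problems in NC'', {\em Algorithmica} 29 (2001), 371--395.

\bibitem{NNS} J. Naor, M. Naor and A. A. Sch\"affer, ``Fast parallel algorithms for chordal graphs'', {\em SIAM J. Comput.} 18 (1989), 327--349.

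\bibitem{Tucker} A. Tucker, ``A reduction procedure for coloring perfect $K_4$-free graphs'', {\em J. Combin. Theory Ser. B} 43 (1987), 151--172.

\bibitem{Vaidya} P. M. Vaidya, ``A new algorithm for minimizing convex functions over convex sets'', {\em Math. Programming} 73 (1996), 291--341.

\end{thebibliography}
\end{document}
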